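\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem*{theorem*}{Main Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\cV}{\mathscr{V}}
\newcommand{\unif}{\varpi}

\numberwithin{equation}{subsection}

\begin{document}
\title[Anosov automorphisms of K3 surfaces]{Anosov automorphisms of K3 surfaces over non-archimedean local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
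Let $K$ be a non-archimedean local field and $X$ a K3 surface over $K$. A nonzero regular $2$-form defines a measure on the compact manifold $X(K)$ that is invariant under all automorphisms of $X$. We prove that an automorphism can be ergodic and have positive entropy for this measure. In fact, for every $K$, the product of the three Vieta involutions is an ergodic Anosov diffeomorphism of the whole of $X(K)$ for an open set of surfaces of degree $(2,2,2)$ in $(\Pro^1)^3$, and a second explicit automorphism is Anosov and Bernoulli. This solves the existence problem that corresponds, over such fields, to a question of Cantat on complex K3 surfaces. For $K=\Q_p$ we deduce a classification of the orbit closures and the invariant measures of the group generated by the involutions.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Let $K$ be a local field, $X$ a K3 surface over $K$ with $X(K)\neq\emptyset$, and $\omega$ a nonzero regular $2$-form on $X$. Rescaling $|\omega|$ to have mass one, we obtain the \emph{canonical measure} $\mu$ on $X(K)$, which is preserved by every automorphism of $X$. For $K=\C$, Cantat~\cite[Chapter~3]{cantat} asked whether an automorphism of positive topological entropy must have positive entropy with respect to $\mu$. This question and the companion question of ergodicity appear as Conjecture~7.1 and Question~7.2 in~\cite{tosatti}. The classical automorphisms with both properties are the Kummer examples, induced by linear automorphisms of abelian surfaces.

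When $K$ is non-archimedean, no such general statement can hold. An automorphism that extends to a proper model over the valuation ring permutes the congruence classes of every level, so its entropy on $X(K)$ is zero. The Kummer construction does not provide expansion either, because the eigenvalues of the linear map have absolute value one. The problem therefore becomes one of existence: \emph{can an automorphism of a K3 surface over $K$ have positive entropy, or be ergodic, with respect to $\mu$?} To our knowledge no example was known, over any such field. We show that the answer is positive for every $K$.

We work with \emph{Wehler surfaces}: smooth surfaces of degree $(2,2,2)$ in $(\Pro^1)^3$ whose three projections to $(\Pro^1)^2$ are finite. These are K3 surfaces, and the projections are double covers, with involutions $\sigma_x$, $\sigma_y$ and $\sigma_z$. Set
\begin{equation*}
 f=\sigma_z\sigma_y\sigma_x
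 \quad\text{and}\quad
 \tilde f=(\sigma_z\sigma_x\sigma_y\sigma_x)(\sigma_z\sigma_y)(\sigma_z\sigma_x).
\end{equation*}

\begin{theorem*}
Let $K$ be any non-archimedean local field, and let $q$ be the cardinality of its residue field. There is a nonempty open set of Wehler surfaces $X$ over $K$, with $X(K)\neq\emptyset$, such that $f$ and $\tilde f$ are Anosov diffeomorphisms of $X(K)$. With respect to the canonical measure, $f$ is ergodic and $\tilde f$ is Bernoulli, with entropies
\begin{equation*}
 h_\mu(f)=\frac{\log q}{q+1}
 \quad\text{and}\quad
 h_\mu(\tilde f)=\frac{3\log q}{q+1}.
\end{equation*}
\end{theorem*}

This combines Theorems~\ref{thm:f} and~\ref{thm:ftilde}, in which both maps are conjugated to explicit subshifts of finite type. We add three comments.

First, the open set is defined by a congruence on the equation of $X$, see~\eqref{eq:F}. Thus ergodicity persists under all small deformations of the surface in $(\Pro^1)^3$. By the Chinese remainder theorem, for every finite set of primes there are Wehler surfaces over $\Q$ for which $f$ is Anosov and ergodic on $X(\Q_p)$ at each of these primes.

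Second, the periodic points of $f$ are dense in $X(K)$ and their periods are unbounded, although $f$ has only finitely many geometric periodic points of each period (Corollary~\ref{cor:periodic}). For $K=\Q_p$, the group $\Gamma=\langle\sigma_x,\sigma_y,\sigma_z\rangle$ has finitely many finite orbits in $X(K)$, all its other orbits are dense, and $\mu$ is its only non-atomic ergodic invariant probability measure (Theorem~\ref{thm:group}).

Third, the Anosov property necessarily depends on the ground field. Every automorphism of a K3 surface over $K$ has an iterate that acts isometrically on some open set of $K'$-points, for a suitable finite extension $K'$ of $K$ (Proposition~\ref{prop:extension}).

We stress that the questions in~\cite{cantat,tosatti} were posed over $\C$, and that our results say nothing about the complex case.

\subsection*{Example: a surface over $\Q_2$}
Let $X$ be a Wehler surface over $\Q_2$ whose equation is congruent modulo $4$ to
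\begin{equation*}
 (z^2-z+1)(x^2+xy+y^2+2+2x^2y^2)+x+yz=0.
\end{equation*}
All points of $X(\Q_2)$ have coordinates in $\Z_2$, and they fall into six residue classes modulo $2$. The map $f$ sends four of these classes isometrically to other classes, as follows:
\begin{gather*}
 (0,0,1)\longrightarrow(1,0,0),\\
 (0,0,0)\longrightarrow(1,1,0)\longrightarrow(1,0,1)\longrightarrow(0,1,1).
\end{gather*}
The special fiber contains the line $L=\{x=y=0\}$, along which $\sigma_z$ does not extend to the model. As a result, $f$ cuts the last class of each chain into two strips. It stretches the strips by a factor $2$ in one direction, compresses them by the same factor in the other, and lays one of them across the first class of each chain. In other words, it acts there as a baker's map. The stretched direction is transported along each chain to a position in which it is stretched again, and this makes $f$ hyperbolic. The first return map to $\{x\equiv y\equiv0\}$ is the shift on two symbols, with return times $2$ and $4$.

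For large $q$ there are about $q^2$ residue classes, only $q$ of which lie on $L$. The difficulty is to control the long isometric excursions between two visits to $L$: every class must reach $L$, and no excursion may end in a tangency. We achieve this by choosing a singular special fiber on which the three involutions become affine transformations of a two-dimensional torus.

\subsection*{Related results}

\subsubsection*{Complex and real K3 surfaces}
By a theorem of Ghys~\cite{ghys}, the only compact complex surfaces with a holomorphic Anosov diffeomorphism are tori, so the Anosov assertion of the Main Theorem has no analog for complex K3 surfaces. Cao~\cite{cao} recently constructed automorphisms of complex projective K3 surfaces that have positive topological entropy and are not ergodic. The strategy of controlling dynamics through a singular fiber on which it is explicit was used over the real numbers by Moncet~\cite{moncet} and by Cao.

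\subsubsection*{Non-archimedean dynamics in dimension two}
Horseshoes and attractors in the non-archimedean affine plane were studied by Arrowsmith and Vivaldi~\cite{AV}, by Allen, DeMark and Petsche~\cite{ADP}, and by Petsche~\cite{petsche}. Our coding argument is an ultrametric form of the classical cone method, for which see~\cite[Chapter~III]{moser}. For K3 automorphisms in residue characteristic zero, Filip~\cite{filip} constructed invariant currents and an invariant measure; these live on the Berkovich space rather than on $X(K)$. Cantat and Jang~\cite{CJ} classified orbit closures and stationary measures for groups acting on the $\Z_p$-points of affine surfaces, where the action is equicontinuous. We borrow their use of $p$-adic flows in Section~\ref{sec:group}. For groups acting on complex surfaces, see~\cite{CD}.

\subsubsection*{Boundedness of periods}
Fakhruddin~\cite[Theorem~2]{fakh1} proved that the periods of the rational periodic points over a $p$-adic field are bounded when the map extends to a proper model. He asked whether a self-map of a $p$-adic variety with finitely many geometric periodic points of each period has only finitely many rational periodic points~\cite[Question~1]{fakh1}. H\'enon horseshoes show that this fails for affine varieties. Corollary~\ref{cor:periodic} shows that it also fails for automorphisms of smooth projective surfaces.

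\subsection*{Structure of the paper}
In Section~\ref{sec:prelim} we recall what we need about Wehler surfaces and residue discs. Section~\ref{sec:surfaces} introduces our surfaces and describes the action of the involutions on their rational points. In Section~\ref{sec:coding} we give a finite criterion for a word in the involutions to be Anosov, and in Section~\ref{sec:main} we verify it for $f$ and $\tilde f$. Section~\ref{sec:group} treats the group $\Gamma$ over $\Q_p$, and Section~\ref{sec:extension} treats extensions of $K$. We end with some questions.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation and conventions}
From now on, $K$ is a non-archimedean local field of arbitrary characteristic, with valuation ring $R$, uniformizer $\unif$ and residue field $k$ of cardinality $q$. We normalize the absolute value by $|\unif|=1/q$, and we give $K^2$ the maximum norm. We write $K^a$ for an algebraic closure of $K$, and $R\langle\zeta\rangle$ for the ring of power series over $R$ in the variables $\zeta$ whose coefficients tend to zero. Maps are composed from right to left.

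Let $M$ be a compact $K$-analytic manifold of dimension two, with a continuous norm on its tangent bundle. An analytic diffeomorphism $\phi$ of $M$ is \emph{Anosov} if the tangent bundle is the direct sum of two continuous $D\phi$-invariant line fields $E^u$ and $E^s$ such that the norms of $D\phi^{-n}|_{E^u}$ and $D\phi^n|_{E^s}$ decay exponentially as $n\to+\infty$, uniformly on $M$. This property does not depend on the norm.

We will use that an isometric map from a compact metric space to itself is surjective.

\subsection{Wehler surfaces}
A polynomial $F\in K[x,y,z]$ of degree at most two in each variable determines a form of degree $(2,2,2)$ on $(\Pro^1)^3$. For $F$ in a dense Zariski open set, its zero scheme $X$ is a Wehler surface. If $F=Ax^2+Bx+C$ with $A,B,C\in K[y,z]$, then
\begin{equation}\label{eq:vieta}
 \sigma_x(x,y,z)=(-x-B/A,\,y,\,z),
\end{equation}
and similarly for $\sigma_y$ and $\sigma_z$. The form $\omega=dy\wedge dz/\partial_xF$ generates the canonical bundle of $X$, and each involution multiplies it by $-1$. We set $g=\sigma_y\sigma_x$, so that $f=\sigma_zg$.

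\begin{lemma}\label{lemm:nocurve}
The automorphism $g$ has infinite order, and no curve in $X\otimes_KK^a$ is periodic under $f$.
\end{lemma}
\begin{proof}
This is standard. Let $H_x,H_y,H_z$ be the classes of the fibers of the three coordinates. A fiber of $x$ projects to a curve of degree $(2,2)$ in the $(y,z)$-plane. Hence $H_x+\sigma_x^*H_x=2H_y+2H_z$, while $\sigma_x^*$ fixes $H_y$ and $H_z$; likewise for the other involutions. For a curve $C$, let $d=(d_x,d_y,d_z)$ be its intersection numbers with these classes. This vector is nonzero and has nonnegative entries. The corresponding vector for $f(C)$ is
\begin{equation*}
 (-d_x+2d_y+2d_z,\ -2d_x+3d_y+6d_z,\ -6d_x+10d_y+15d_z).
\end{equation*}
This linear map has eigenvalues $-1$ and $9\pm4\sqrt5$. If $C$ were periodic, then $d$ would be an eigenvector for $-1$, which contradicts nonnegativity.

The vector for $g(C)$ has the same first two entries, and third entry $d_z$. Thus $g$ increases $d_y-d_x$ by $4d_z$. Taking a curve with $d_z>0$, we see that $g$ has infinite order.
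\end{proof}

\subsection{Residue discs and directions}\label{ss:discs}
We call a map $\Phi\colon R^2\to R^2$ \emph{nearly affine} if
\begin{equation*}
 \Phi(\zeta)=A\zeta+b+\unif\Psi(\zeta),\qquad A\in\mathrm{GL}_2(R),\quad b\in R^2,\quad \Psi\in R\langle\zeta_1,\zeta_2\rangle^2.
\end{equation*}
Since $\Psi$ is $1$-Lipschitz, such a map satisfies
\begin{equation}\label{eq:secant}
 \|\Phi(\zeta)-\Phi(\zeta')-A(\zeta-\zeta')\|\leq q^{-1}\|\zeta-\zeta'\|.
\end{equation}
It is therefore a bijective isometry, and its derivative is everywhere congruent to $A$ modulo $\unif$. By Hensel's lemma, the nearly affine maps form a group.

Let $\cU$ be a smooth $R$-scheme of relative dimension two, and let $s\in\cU(k)$. The \emph{residue disc} $D_s$ is the set of points of $\cU(R)$ that reduce to $s$. If $(t_1,t_2)$ are \'etale coordinates on $\cU$ that vanish at $s$, then $(t_1/\unif,t_2/\unif)$ is a bijection $D_s\to R^2$. A \emph{chart} on $D_s$ is such a bijection, possibly followed by a nearly affine map.

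A chart defines a distance on $D_s$ and a norm on its tangent spaces. It also identifies $k^2$ with the tangent space $T_s\cU_k$, through $(dt_1,dt_2)$ followed by the reduction of the linear part $A$. A nonzero vector in $K^2$ can be scaled to have norm one and then reduced, which gives a line in $k^2=T_s\cU_k$. In this way we define the \emph{direction} of a nonzero tangent vector to $D_s$. The direction of a pair of distinct points of $D_s$ is the direction of their difference.

\begin{lemma}\label{lemm:etale}
Distances, norms and directions do not depend on the chart. If a morphism $\phi\colon\cU\to\cU'$ of smooth $R$-schemes is \'etale at $s$, then $\phi\colon D_s\to D_{\phi(s)}$ is nearly affine in charts. It is a bijective isometry, and it acts on directions through the differential of $\phi_k$ at $s$.
\end{lemma}
\begin{proof}
In \'etale coordinates, $\phi$ is a pair of power series over $R$, with constant term divisible by $\unif$ and invertible linear part. After the substitution $t=\unif\zeta$ and division by $\unif$, the terms of degree $d$ are multiplied by $\unif^{d-1}$. So the resulting map is nearly affine, and we can apply~\eqref{eq:secant}. The first assertion is the case $\phi=\mathrm{id}$.
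\end{proof}

If $\omega$ generates $\Omega^2_{\cU/R}$ at $s$, then in any chart it equals $\unif^2d\zeta_1\wedge d\zeta_2$ times a function of absolute value one. Thus $|\omega|$ is $q^{-2}$ times the Haar probability measure of $R^2$.

\section{The surfaces and their reduction}\label{sec:surfaces}
\subsection{The equation}
Let $k_2$ be the quadratic extension of $k$, with conjugation $\alpha\mapsto\bar\alpha=\alpha^q$. Fix a generator $\lambda$ of $k_2^\times$. Then $\rho=\bar\lambda/\lambda$ generates the group of elements of norm one, which has order $q+1$. Choose lifts $\kappa,\delta\in R$ of $\lambda+\bar\lambda$ and $\lambda\bar\lambda$, and put
\begin{equation*}
 c(z)=z^2-\kappa z+\delta,\qquad N(x,y)=x^2+\kappa xy+\delta y^2.
\end{equation*}
Modulo $\unif$, the polynomial $c$ has no zero in $k$, and $N$ has no zero in $k^2$ except the origin. Until the end of Section~\ref{sec:group}, $X$ denotes a Wehler surface with an equation $F\in R[x,y,z]$ that satisfies
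\begin{equation}\label{eq:F}
 F\equiv c(z)\bigl(N(x,y)+\unif+\unif x^2y^2\bigr)+x+yz\pmod{\unif^2}.
\end{equation}
The congruence class is open and Zariski dense in the space of equations, so these surfaces form a nonempty open set. Let $\cX\subset(\Pro^1_R)^3$ be the model defined by $F$. Let $U$ be the open part of $\cX_k$ on which $x,y,z$ are finite and $c(z)\neq0$. We set $S=U(k)$.

\begin{lemma}\label{lemm:points}
Every point of $X(K)$ has coordinates in $R$, and therefore reduces to a point of $S$.
\end{lemma}
\begin{proof}
Write $x=x_1/x_0$, $y=y_1/y_0$ and $z=z_1/z_0$, with coprime pairs in $R$. The value $c^*=z_1^2-\kappa z_0z_1+\delta z_0^2$ is a unit. Modulo $\unif^2$, the equation reads
\begin{equation*}
 c^*\bigl(N(x_1y_0,x_0y_1)+\unif x_0^2y_0^2+\unif x_1^2y_1^2\bigr)+x_0y_0z_0(x_1y_0z_0+x_0y_1z_1)\equiv0.
\end{equation*}
If $\unif$ divides one of $x_0$ and $y_0$, then reducing modulo $\unif$ shows that it divides both. The left-hand side is then congruent to $\unif c^*x_1^2y_1^2$, which is nonzero modulo $\unif^2$. So we may take $x_0=y_0=1$. If $\unif$ divides $z_0$, then it divides $N(x,y)$, and hence $x$ and $y$. The left-hand side is then congruent to $\unif c^*$, which is again impossible.
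\end{proof}

\subsection{Torus coordinates on the special fiber}
Set $\theta=\lambda-\bar\lambda$, and consider the following functions on $U\otimes_kk_2$:
\begin{equation*}
 w=x+\bar\lambda y,\qquad \bar w=x+\lambda y,\qquad u=\frac{z-\bar\lambda}{z-\lambda},\qquad v=1+\theta(z-\lambda)w.
\end{equation*}

\begin{prop}\label{prop:torus}
The pair $(u,v)$ is an isomorphism from $U\otimes_kk_2$ to $(\Gm\setminus\{1\})\times\Gm$. It maps $S$ onto the set of pairs $(\rho^a,\rho^b)$ with $a,b\in\Z/(q+1)$ and $a\neq0$, and it maps the line $x=y=0$ to the curve $v=1$. The birational involutions of $U$ obtained by reducing~\eqref{eq:vieta} are
\begin{equation*}
 \sigma_x(u,v)=\Bigl(u,\frac1{uv}\Bigr),\qquad
 \sigma_y(u,v)=\Bigl(u,\frac{\rho}{uv}\Bigr),\qquad
 \sigma_z(u,v)=(v,u).
\end{equation*}
\end{prop}
\begin{proof}
Let $\bar v=1-\theta(z-\bar\lambda)\bar w$. The functions $(z,v,\bar v)$ are coordinates on the open set $c(z)\neq0$ of $\A^3_{k_2}$. We have $w\bar w=N(x,y)$ and
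\begin{equation*}
 (z-\lambda)w-(z-\bar\lambda)\bar w=-\theta(x+yz),
\end{equation*}
so that
\begin{equation*}
 v\bar v=1-\theta^2\bigl(c(z)N(x,y)+x+yz\bigr).
\end{equation*}
Thus $U$ is defined by $v\bar v=1$. Since $u$ identifies $\A^1\setminus\{\lambda,\bar\lambda\}$ with $\Gm\setminus\{1\}$, we obtain the isomorphism. A point is $k$-rational if and only if $u^q=u^{-1}$ and $v^q=v^{-1}$, which gives the description of $S$.

Next, we have
\begin{equation*}
 \theta^2w=(u-1)(v-1),\qquad \theta^2\bar w=(u^{-1}-1)(v^{-1}-1).
\end{equation*}
Hence $x=y=0$ is equivalent to $v=1$, and both $x$ and $y$ are symmetric in $u$ and $v$. Moreover, $-\theta y=w-\bar w$ and $\theta x=\lambda w-\bar\lambda\bar w$. Up to adding functions of $u$ alone, $-\theta^3y$ and $\theta^3x$ are therefore equal to
\begin{equation*}
 (u-1)\Bigl(v+\frac1{uv}\Bigr)\quad\text{and}\quad(u-1)\Bigl(\lambda v+\frac{\bar\lambda}{uv}\Bigr),
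\end{equation*}
respectively. So each of the three maps in the statement is a nontrivial involution that fixes the appropriate two coordinates. A double cover has at most one such involution.
\end{proof}

In particular, $\cX$ is smooth over $R$ along $U$, and $\omega$ generates $\Omega^2_{\cX/R}$ there. By Lemma~\ref{lemm:points}, $X(K)$ is the disjoint union of the $q(q+1)$ residue discs $D_s$ with $s\in S$, and these all have the same measure.

We will denote the point $(\rho^a,\rho^b)$ of $S$ by $(a,b)$, and we set
\begin{equation*}
 L=\{(a,b)\in S\mid b=0\}.
\end{equation*}
These are the $q$ points of $S$ on the line $x=y=0$. We describe directions by means of the coordinates $(du/u,dv/v)$ on the tangent spaces of $U\otimes_kk_2$. The direction $[1:0]$ is called \emph{horizontal}. At a point of $L$, it is the tangent to the line $x=y=0$.

Modulo $\unif$, the leading coefficients of $F$ in $x$, $y$ and $z$ are $c(z)$, $\delta c(z)$ and $N(x,y)$. Hence $\sigma_x$ and $\sigma_y$ are local isomorphisms of $\cX$ at every point of $S$, and $\sigma_z$ is a local isomorphism at every point of $S\setminus L$. Lemma~\ref{lemm:etale} applies at these points. The discs are permuted according to
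\begin{equation}\label{eq:ab}
\begin{gathered}
 \sigma_x(a,b)=(a,-a-b),\qquad \sigma_y(a,b)=(a,1-a-b),\\
 \sigma_z(a,b)=(b,a)\quad\text{for }b\neq0,
\end{gathered}
\end{equation}
and directions are transformed by the linear parts of these formulas.

\subsection{The involution along the line}
It remains to describe $\sigma_z$ on the set
\begin{equation*}
 T=\bigcup_{s\in L}D_s=\{P\in X(K)\mid x(P),y(P)\in\unif R\}.
\end{equation*}
This set is preserved by $\sigma_z$. Write $z'=z\circ\sigma_z$, and for each $s\in L$ choose a lift $z_s\in R$ of the $z$-coordinate of $s$. The $z_s$ form a set of representatives of $k$.

\begin{prop}\label{prop:baker}
The map $(z,z')\colon T\to R^2$ is a bijection, under which $\sigma_z$ becomes the exchange of the two coordinates. For every $s\in L$, the pair
\begin{equation*}
 \bigl((z-z_s)/\unif,\ z'\bigr)
\end{equation*}
is a chart on $D_s$, and the direction of its first axis is horizontal.
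\end{prop}
\begin{proof}
Substitute $x=\unif\xi$ and $y=\unif\eta$. By~\eqref{eq:F}, we have
\begin{equation*}
 F/\unif\equiv z^2+(\eta-\kappa)z+(\xi+\delta)\pmod{\unif R[\xi,\eta,z]}.
\end{equation*}
By Hensel's lemma, $T$ is the graph of a function $\xi\in R\langle z,\eta\rangle$ on $R^2$. Vieta's formula then gives
\begin{equation*}
 z'\equiv\kappa-\eta-z\pmod{\unif R\langle z,\eta\rangle}.
\end{equation*}
So $(z,\eta)\mapsto(z,z')$ is nearly affine, and in particular bijective. Since $\sigma_z$ is an involution, it exchanges $z$ and $z'$.

At $s$ we have $\partial_xF=1$. Therefore $(\zeta,\eta)$, where $\zeta=(z-z_s)/\unif$, is a chart on $D_s$, and its first axis has horizontal direction. On this disc, $z'$ is congruent to $\kappa-z_s-\eta$ modulo $\unif R\langle\zeta,\eta\rangle$. Hence $(\zeta,\eta)\mapsto(\zeta,z')$ is nearly affine, with diagonal linear part.
\end{proof}

In these charts $z$ is measured on a scale $q$ times finer than $z'$. This is why the exchange of $z$ and $z'$ acts as a baker's map.

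\section{Symbolic dynamics}\label{sec:coding}
\subsection{The graph of a word}
Let $\ell\geq1$, and let $(\tau_t)_{t\in\Z}$ be an $\ell$-periodic sequence in the group $\langle\sigma_x,\sigma_y\rangle$. Put
\begin{equation*}
 \phi_t=\sigma_z\tau_t,\qquad \phi=\phi_{\ell-1}\cdots\phi_1\phi_0.
\end{equation*}
The \emph{trajectory} of a point $P\in X(K)$ is the sequence $(P_t)_{t\in\Z}$ with $P_0=P$ and $P_{t+1}=\phi_t(P_t)$. Its \emph{itinerary} is the sequence $(s_t)_{t\in\Z}$ in $S$ such that $P_t\in D_{s_t}$.

We define a directed graph $G$ whose vertices, called \emph{states}, are the pairs $(s,t)\in S\times\Z/\ell$. A state is \emph{exceptional} if $\tau_t(s)\in L$, and \emph{regular} otherwise. From a regular state there is one arrow, to $(\sigma_z\tau_t(s),t+1)$. From an exceptional state there are $q$ arrows, one to each state $(s',t+1)$ with $s'\in L$. An arrow is called regular or exceptional according to its source. Every itinerary is a path in $G$.

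The regular arrows define a bijection from the regular states to the states $(s,t)$ with $s\notin L$. They therefore partition the states into cycles and chains. Each chain starts at a state $(s,t)$ with $s\in L$ and ends at an exceptional state. We call these chains \emph{passages}.

For a state on a passage we define two directions $e^u$ and $e^s$. At the first state of the passage, $e^u$ is horizontal. At the last state $(s,t)$, the direction $e^s$ is the one that $\tau_t$ maps to the horizontal direction. We transport both directions to all states of the passage along the regular arrows.

\begin{definition}\label{def:transverse}
The sequence $(\tau_t)$ is \emph{transverse} if every state lies on a passage, and $e^u\neq e^s$ on every passage.
\end{definition}

By~\eqref{eq:ab}, this is a combinatorial condition. We assume it for the rest of this section. Then there is an integer $M$ such that any $M$ consecutive arrows of a path in $G$ include an exceptional one.

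\subsection{Cones and unstable curves}
\begin{lemma}\label{lemm:cone}
Let $(s,t)\to(s',t+1)$ be an arrow, and consider two distinct points of $D_s\cap\phi_t^{-1}(D_{s'})$ whose direction is not $e^s$. Then the direction of their images under $\phi_t$ is not $e^s$. If the arrow is regular, then their distance is preserved. If it is exceptional, then their distance is multiplied by $q$, and the direction of the images is $e^u$.

The same statements hold for tangent vectors. They also hold for $\phi_t^{-1}$, with the roles of $e^u$ and $e^s$ exchanged.
\end{lemma}
\begin{proof}
For a regular arrow this is Lemma~\ref{lemm:etale}. Suppose that the arrow is exceptional. The isometry $\tau_t$ takes the two points to a pair in a disc of $T$ whose direction is not horizontal. In the chart of Proposition~\ref{prop:baker}, their difference is $(\Delta z/\unif,\Delta z')$, with $|\Delta z'|\geq|\Delta z/\unif|$. After applying $\sigma_z$, the difference is $(\Delta z'/\unif,\Delta z)$. This vector is $q$ times as long, and its direction is horizontal. At the state $(s',t+1)$, the horizontal direction is $e^u$, which differs from $e^s$.

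The computation for tangent vectors is identical. For $\phi_t^{-1}=\tau_t^{-1}\sigma_z$, we start from a pair whose direction is not horizontal. By the same computation, $\sigma_z$ expands it by $q$ and makes it horizontal, and $\tau_t^{-1}$ then turns its direction into $e^s$.
\end{proof}

An \emph{unstable curve} at the state $(s,t)$ is a subset $\Lambda$ of $D_s$ that is isometric to $R$, and in which no two points have direction $e^s$. It carries a unique probability measure $\mu_\Lambda$ that gives mass $q^{-n}$ to each closed ball of radius $q^{-n}$, for $n\geq0$. For example, in any chart, the affine lines parallel to a fixed vector of direction $e^u$ partition $D_s$ into unstable curves.

\begin{lemma}\label{lemm:curve}
Let $\Lambda$ be an unstable curve at $(s,t)$, let $(s,t)\to(s',t+1)$ be an arrow, and set $B=\Lambda\cap\phi_t^{-1}(D_{s'})$. Then $B=\Lambda$ if the arrow is regular, and $B$ is a ball of radius $1/q$ in $\Lambda$ if it is exceptional. In both cases, $\phi_t(B)$ is an unstable curve at $(s',t+1)$, and $\phi_t$ maps the normalized restriction of $\mu_\Lambda$ to $B$ to the measure $\mu_{\phi_t(B)}$.
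\end{lemma}
\begin{proof}
Only the exceptional case needs an argument. No two points of $\tau_t(\Lambda)$ have horizontal direction, so $z'\circ\tau_t\colon\Lambda\to R$ is isometric. It is therefore bijective. The set $B$ is the preimage of $z_{s'}+\unif R$ under this map, so it is a ball of radius $1/q$. By Lemma~\ref{lemm:cone}, $\phi_t$ multiplies all distances in $B$ by $q$, and any two points in the image have direction $e^u$. The remaining assertions follow.
\end{proof}

\subsection{The coding theorem}
Let $\Sigma$ be the space of sequences $(s_t)_{t\in\Z}$ such that $(s_t,t)\to(s_{t+1},t+1)$ is an arrow for all $t$. We give $\Sigma$ the Markov measure for which each $s_t$ is uniformly distributed on $S$, and all arrows leaving a given state are equally likely. These two requirements are compatible, because each state receives either one regular arrow or $q$ exceptional arrows.

\begin{theorem}\label{thm:coding}
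Assume that the sequence $(\tau_t)$ is transverse.
\begin{enumerate}
\item \label{it:anosov} The map $\phi$ is an Anosov diffeomorphism of $X(K)$.
\item \label{it:code} The itinerary map is a homeomorphism $X(K)\to\Sigma$. It conjugates $\phi$ to the shift by $\ell$ places, and it maps $\mu$ to the Markov measure. The entropy is $h_\mu(\phi)=\ell(\log q)/(q+1)$.
\item \label{it:ergodic} If $G$ is strongly connected, then $\phi$ is ergodic. If, moreover, $G$ has a closed path of length $\ell$, then $\phi$ is Bernoulli.
\item \label{it:equi} Suppose that $G$ is strongly connected. Let $\Lambda$ be an unstable curve at a state $(s,0)$, and let $\nu$ be a probability measure that is absolutely continuous with respect to $\mu_\Lambda$. Then $\frac1n\sum_{i=0}^{n-1}\phi^i_*\nu$ converges weakly to $\mu$.
\end{enumerate}
\end{theorem}
\begin{proof}
\eqref{it:anosov} Let $(P_t)$ be the trajectory of $P$. Let $C_t$ be the compact set of tangent lines at $P_t$ whose direction is not $e^s$. By Lemma~\ref{lemm:cone}, $D\phi_t$ maps $C_t$ into $C_{t+1}$, and vectors in these lines are expanded by a factor at least $q^{\lfloor n/M\rfloor}$ in $n$ steps.

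Since $\phi_t$ preserves $|\omega|$, its Jacobian in charts has absolute value one. We measure the distance between the lines spanned by vectors $\alpha$ and $\beta$ by $|\det(\alpha,\beta)|/(\|\alpha\|\,\|\beta\|)$. Then the images of the sets $C_{-n}$ in $C_0$ form a decreasing sequence of nonempty compact sets, of diameter at most $q^{-2\lfloor n/M\rfloor}$. Their intersection is a single line $E^u(P)$. For fixed $n$ the image of $C_{-n}$ depends continuously on $P$, and the bound on the diameter is uniform. So $E^u$ is continuous. It is invariant and uniformly expanded, and its direction is $e^u$ by Lemma~\ref{lemm:cone}.

Reversing time, we obtain a continuous invariant line field $E^s$ of direction $e^s$ that is uniformly contracted. The two fields are everywhere distinct, because $e^u\neq e^s$.

\eqref{it:code} The itinerary map is continuous, and it intertwines $\phi$ with the shift by $\ell$ places. Suppose that two distinct points have the same itinerary. Their direction differs from $e^s$ or from $e^u$. By Lemma~\ref{lemm:cone}, their distance then tends to infinity in forward or in backward time. This is impossible, since residue discs have diameter one. So the itinerary map is injective.

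Now let $(s_0,0)\to\cdots\to(s_n,n)$ be a path containing $r$ exceptional arrows, and let $\Lambda$ be an unstable curve at $(s_0,0)$. By Lemma~\ref{lemm:curve} and induction, the points of $\Lambda$ that follow this path form a ball of radius $q^{-r}$. We partition $D_{s_0}$ into parallel unstable lines and apply Fubini's theorem. It follows that the set of all points of $X(K)$ that follow the path has measure $q^{-r}/|S|$. Since every $\phi_t$ preserves $\mu$, the same formula holds for paths that start at any other time. Hence the image of $\mu$ is the Markov measure.

In particular, the image of the itinerary map meets every nonempty cylinder. Since $X(K)$ is compact, this map is a homeomorphism onto $\Sigma$. Finally, at each of the $\ell$ steps the state is exceptional with probability $|L|/|S|=1/(q+1)$, and it then has $q$ equally likely successors. This gives the entropy.

\eqref{it:ergodic} If $G$ is strongly connected, then the successive blocks of $\ell$ arrows form an irreducible finite Markov chain, which is ergodic. A closed path of length $\ell$ makes this chain aperiodic. An irreducible aperiodic finite Markov chain is Bernoulli, by the theorem of Friedman and Ornstein~\cite{FO}.

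\eqref{it:equi} Under $\mu_\Lambda$, the forward itinerary is the Markov chain started at $(s,0)$. So for $\nu=\mu_\Lambda$ the claim follows by applying the ergodic theorem for irreducible finite chains to cylinder sets. In general, the paths of length $n\ell$ partition $\Lambda$ into balls whose radii tend uniformly to zero as $n\to\infty$. Thus $\nu$ can be approximated in total variation by convex combinations of the normalized restrictions of $\mu_\Lambda$ to such balls. By Lemma~\ref{lemm:curve}, $\phi^n$ maps each of these restrictions to the measure of an unstable curve, and the claim follows from the first case.
\end{proof}

\section{Two Anosov automorphisms}\label{sec:main}
We now check the hypotheses of Theorem~\ref{thm:coding} for $f$ and $\tilde f$.

\subsection{The product of the three involutions}
\begin{theorem}\label{thm:f}
The map $f$ is an Anosov diffeomorphism of $X(K)$. It is ergodic with respect to $\mu$, with entropy $(\log q)/(q+1)$. Every orbit visits $T$, and the first return map to $T$ is conjugate to the full shift on the symbols $1,\ldots,q$, with return time $2j$ on the symbol $j$.
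\end{theorem}
\begin{proof}
Here $\ell=1$ and $\tau_0=g$. By~\eqref{eq:ab}, we have $g(a,b)=(a,b+1)$, and $g$ acts trivially on directions. So the state $(a,b)$ is exceptional if and only if $b=-1$, and at such a state $e^s=[1:0]$. The regular arrows are $(a,b)\to(b+1,a)$, and they exchange the directions $[1:0]$ and $[0:1]$.

Let $1\leq j\leq q$. The passage that starts at $(-j,0)$ runs through the states
\begin{equation*}
 (i-j,\,i)\longrightarrow(i+1,\,i-j),\qquad i=0,1,\ldots,j-1,
\end{equation*}
in this order. Indeed, in this range we have $i\not\equiv-1$ modulo $q+1$, and $i-j\equiv-1$ only for $i=j-1$. This passage has $2j$ states. Since
\begin{equation*}
 \sum_{j=1}^q2j=q(q+1)=|S|,
\end{equation*}
the $q$ passages contain all the states. Each passage has an odd number of regular arrows, so at its last state $e^u=[0:1]\neq e^s$. This proves transversality.

The last state of each passage is joined to the first state of every passage. So $G$ is strongly connected, and its paths are the arbitrary concatenations of passages. All the assertions now follow from Theorem~\ref{thm:coding}.
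\end{proof}

\begin{cor}\label{cor:periodic}
For every $n\geq1$, the map $f^n$ has finitely many fixed points in $X(K^a)$. The periodic points of $f$ in $X(K)$ are dense, and their least periods are exactly the positive even integers. If $p_n$ is the number of fixed points of $f^n$ in $X(K)$, then
\begin{equation*}
 \exp\sum_{n\geq1}p_n\frac{t^n}{n}=\frac{1}{1-t^2-t^4-\cdots-t^{2q}}.
\end{equation*}
\end{cor}
\begin{proof}
The first assertion follows from Lemma~\ref{lemm:nocurve}. By the proof of Theorem~\ref{thm:f}, $f$ is conjugate to the shift on the paths in a bouquet of $q$ loops, of lengths $2,4,\ldots,2q$. This gives the density of the periodic points and the formula. All periods are even, and the shortest loop gives period $2$. For $m\geq2$, one loop of length $4$ followed by $m-2$ loops of length $2$ gives least period $2m$.
\end{proof}

\subsection{A Bernoulli automorphism}
Since its return times to $T$ are even, $f$ is not mixing. The following theorem completes the proof of the Main Theorem.

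\begin{theorem}\label{thm:ftilde}
The map $\tilde f$ is an Anosov diffeomorphism of $X(K)$. It is Bernoulli with respect to $\mu$, with entropy $3(\log q)/(q+1)$.
\end{theorem}
\begin{proof}
Here $\ell=3$, with $\tau_0=\sigma_x$, $\tau_1=\sigma_y$ and $\tau_2=\sigma_x\sigma_y\sigma_x$. By~\eqref{eq:ab},
\begin{equation*}
 \tau_t(a,b)=(a,\epsilon_t-a-b),\qquad(\epsilon_0,\epsilon_1,\epsilon_2)=(0,1,-1),
\end{equation*}
where $\epsilon_t$ is $3$-periodic. Along regular arrows, the state at time $t$ can thus be written as $(a_t,a_{t-1})$, where
\begin{equation}\label{eq:recursion}
 a_{t+1}+a_t+a_{t-1}=\epsilon_t\quad\text{in }\Z/(q+1).
\end{equation}
This state is exceptional if and only if~\eqref{eq:recursion} yields $a_{t+1}=0$. Every solution of~\eqref{eq:recursion} satisfies
\begin{equation}\label{eq:drift}
 a_{t+3}-a_t=\epsilon_{t+2}-\epsilon_{t+1}=
 \begin{cases}-2&\text{if }3\mid t,\\ 1&\text{otherwise.}\end{cases}
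\end{equation}
So every solution takes the value $0$. There is therefore no cycle of regular arrows, and every state lies on a passage.

Consider a passage that starts at time $r+1$; we call $r\in\{0,1,2\}$ its \emph{type}. It corresponds to a solution with $a_r=0$ and $a_{r+1}\neq0$. Let $j\geq2$ be minimal such that $a_{r+j}=0$. The passage has $j-1$ states, and its last state is joined to the first state of every passage of type $r+j-1$ modulo $3$.

The direction $e^u$ at time $t$ is $[\dot a_t:\dot a_{t-1}]$, where $(\dot a_t)$ solves the homogeneous form of~\eqref{eq:recursion} over $k$, with $\dot a_r=0$ and $\dot a_{r+1}=1$. This solution is $0,1,-1,0,1,-1,\ldots$. At the last state, $\tau_{r+j-1}$ maps $e^u$ to $[\dot a_{r+j-1}:\dot a_{r+j}]$. Thus $e^u=e^s$ if and only if $3$ divides $j$. We show that this never happens.

Suppose first that $r\neq0$. By~\eqref{eq:drift}, $a_{r+3i}=i\neq0$ for $1\leq i\leq q$. One of the indices $r+1$ and $r+2$, say $r'$, is not divisible by $3$. The terms $a_{r'+3i}$ with $0\leq i\leq q$ take all values in $\Z/(q+1)$. Hence $j\leq3q+2$, and $3\nmid j$.

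Suppose now that $r=0$, and write $a_1=-d$ with $1\leq d\leq q$. Then $a_2=1+d$, and
\begin{equation*}
 a_{3i}=-2i,\qquad a_{3i+1}=i-d,\qquad a_{3i+2}=i+1+d.
\end{equation*}
The last two sequences first vanish at $i=d$ and $i=q-d$, respectively. The first one does not vanish for $1\leq i\leq q/2$, and $\min(d,q-d)\leq q/2$. Therefore
\begin{equation}\label{eq:j}
 j=\min\{3d+1,\ 3(q-d)+2\},
\end{equation}
which is not divisible by $3$. This proves transversality.

To see that $G$ is strongly connected, it suffices to find a passage of each type $r$ with $j\equiv2$ modulo $3$, since such a passage leads to all passages of type $r+1$. For $r=0$ take $a_1=1$, and for $r=1$ take $a_2=-1$; in both cases $j=2$. For $r=2$ take $a_3=1$; then $(a_2,\ldots,a_7)=(0,1,-1,1,-1,0)$, so that $j=5$.

Finally, for $r=0$ and $d=1$, formula~\eqref{eq:j} gives $j=4$. This passage has three states and leads back to itself, so $G$ has a closed path of length $3$. We conclude by Theorem~\ref{thm:coding}.
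\end{proof}

\section{Orbits and invariant measures over $\Q_p$}\label{sec:group}
In this section $K=\Q_p$, and $\Gamma=\langle\sigma_x,\sigma_y,\sigma_z\rangle$.

\subsection{Flows along the fibers}
We use the following theorem of Bell and Poonen~\cite[Theorem~1]{poonen}. If $h\in\Z_p\langle\zeta_1,\zeta_2\rangle^2$ is congruent to the identity modulo $p^2$, then there exists $\Phi\in\Z_p\langle n,\zeta_1,\zeta_2\rangle^2$ such that $\Phi(n,\cdot)=h^n$ for all integers $n\geq0$. By continuity, $\Phi$ defines an action of $\Z_p$ on $\Z_p^2$.

By Proposition~\ref{prop:torus}, $g^{p+1}$ reduces to the identity of $U$. In a chart on any residue disc, it is therefore congruent to a translation modulo $p$. Its $p$-th power is congruent to the identity modulo $p$, and
\begin{equation*}
 h=g^{(p+1)p^2}
\end{equation*}
is congruent to the identity modulo $p^2$. So the iterates of $h$ extend to a continuous action of $\Z_p$ on $X(K)$ that preserves each residue disc and the function $z$.

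Let $Z\subset X$ be the fixed locus of $h$. It is a proper Zariski closed subset, by Lemma~\ref{lemm:nocurve}. Let $\Omega$ be the set of points of $X(K)\setminus Z$ whose reduction $(a,b)$ satisfies $b=-1$. For $P\in\Omega$, let $\nu_P$ be the image of the Haar probability measure of $\Z_p$ under the orbit map $n\mapsto h^n(P)$.

\begin{lemma}\label{lemm:arc}
For every $P\in\Omega$, the averages $\frac1n\sum_{i=0}^{n-1}f^i_*\nu_P$ converge weakly to $\mu$.
\end{lemma}
\begin{proof}
On the residue disc of $P$, choose a chart with first coordinate $(z-z(P))/p$. The level set $\Lambda$ of $z$ through $P$ is then an affine line, of direction $[0:1]$. Since $b=-1$, the direction $e^s$ for $f$ is $[1:0]$, so $\Lambda$ is an unstable curve.

The orbit map $\Z_p\to\Lambda\cong\Z_p$ is given by an element of $\Z_p\langle n\rangle$, which is not constant because $P\notin Z$. Its derivative has finitely many zeros, and away from these the map is a local diffeomorphism. Thus $\nu_P$ is absolutely continuous with respect to $\mu_\Lambda$, and Theorem~\ref{thm:coding}\eqref{it:equi} applies.
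\end{proof}

\subsection{Classification}
\begin{theorem}\label{thm:group}
The group $\Gamma$ has finitely many finite orbits in $X(\Q_p)$, and all its other orbits are dense. Its ergodic invariant probability measures are $\mu$ and the uniform measures on the finite orbits.
\end{theorem}
\begin{proof}
The set $Z_0=\bigcap_{\gamma\in\Gamma}\gamma(Z)$ is a proper Zariski closed $\Gamma$-invariant subset of $X$. It is finite, by Lemma~\ref{lemm:nocurve}. The map $g$ preserves $Z$ and increases $b$ by one, so every point of $X(K)\setminus Z$ has a $g$-iterate in $\Omega$. Hence the $\Gamma$-translates of $\Omega$ cover $X(K)\setminus Z_0$.

For $P\in\Omega$, the closure of $\Gamma P$ supports all the measures $f^i_*\nu_P$. By Lemma~\ref{lemm:arc} it supports $\mu$, so it is the whole of $X(K)$. This proves the first assertion.

Now let $\nu$ be an ergodic $\Gamma$-invariant probability measure. If $\nu(Z_0)>0$, then $\nu$ is the uniform measure on a finite orbit. Otherwise $\nu(\Omega)>0$, since $\Gamma$ is countable. The restriction $\nu|_\Omega$ is invariant under $h$, and hence under $\Z_p$. So it equals $\int_\Omega\nu_P\,d\nu(P)$. Each measure $f^i_*(\nu|_\Omega)$ is bounded above by $\nu$. Averaging over $i$, and using Lemma~\ref{lemm:arc} and dominated convergence, we obtain $\nu(\Omega)\mu\leq\nu$. The density of $\mu$ with respect to $\nu$ is $\Gamma$-invariant, and therefore constant. So $\nu=\mu$. Conversely, $\mu$ is ergodic by Theorem~\ref{thm:f}.
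\end{proof}

In particular, if $F$ has rational coefficients, then $X(\Q)$ is either finite or dense in $X(\Q_p)$. For K3 surfaces with $p$-adically dense rational points obtained by other methods, see~\cite{pannekoek,KNS}.

\section{Extensions of the ground field}\label{sec:extension}
\subsection{Periodic residue discs}
The next proposition applies to every K3 surface over $K$. Its proof uses weak N\'eron models~\cite{BLR} and the following two results.

The first is due to Jonsson and Nicaise~\cite[\S2.3]{JN}. Let $Y$ be a connected smooth proper $K$-variety with a nonzero canonical form $\omega$, and let $\cV$ be a weak N\'eron model of $Y$. Consider the components of $\cV_k$ along which the order of $\omega$ is minimal. Then the corresponding finite set of divisorial valuations, the \emph{Shilov boundary} of $(Y,\omega)$, does not depend on $\cV$.

The second is due to Hrushovski; see~\cite[Theorem~0.1]{varshavsky}. Let $C$ be a geometrically irreducible $k$-variety with Frobenius endomorphism $\mathrm{Fr}$, and let $\psi$ be a dominant rational self-map of $C$. Then for every large $n$ there is a geometric point $c$ in the domain of $\psi$ with $\psi(c)=\mathrm{Fr}^n(c)$. We apply this in the same way as Fakhruddin~\cite{fakh2} and Amerik~\cite{amerik}.

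\begin{prop}\label{prop:extension}
Let $\phi$ be an automorphism of a K3 surface $Y$ over $K$. There exist a finite extension $K'$ of $K$ and a residue disc $D\subset Y(K')$ of a smooth model such that an iterate of $\phi$ maps $D$ isometrically onto itself. In particular, $\phi$ is not Anosov on $Y(K')$.
\end{prop}
\begin{proof}
After a finite extension, we may assume that $Y(K)\neq\emptyset$. Let $\cV$ be a weak N\'eron model of $Y$. After a further unramified extension, we may assume that the components of $\cV_k$ are geometrically irreducible.

Let $\omega$ be a nonzero regular $2$-form on $Y$. Then $\phi^*\omega$ is a constant multiple of $\omega$. The constant is a unit of $R$, since $Y(K)$ has finite nonzero volume. So $\phi$ permutes the Shilov boundary of $(Y,\omega)$, which is nonempty. Replacing $\phi$ by an iterate, we may assume that it fixes the valuation of a component $C$ of $\cV_k$. It then induces an automorphism of the local ring of $\cV$ at the generic point of $C$. Hence it is a local isomorphism of $\cV$ along a dense open subset $C_0$ of $C$, and it induces a birational self-map $\psi$ of $C_0$ over $k$.

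Choose a geometric point $c$ of $C_0$ with $\psi(c)=\mathrm{Fr}^n(c)$. Since $\psi$ commutes with $\mathrm{Fr}$, the point $c$ is periodic, and its orbit stays in $C_0$. Let $K'$ be a finite unramified extension of $K$ over whose residue field $c$ is defined. By Lemma~\ref{lemm:etale}, an iterate of $\phi$ is a nearly affine map from $D_c$ to itself. All its powers preserve the norms of tangent vectors.
\end{proof}

\section{Further questions}
Let $X$ satisfy~\eqref{eq:F}. By Proposition~\ref{prop:extension}, the Lyapunov exponents of $f$ vanish on a nonempty open subset of $X(K')$ for suitable finite extensions $K'$ of $K$. We do not know whether $f$ nevertheless has positive entropy for the canonical measure on $X(K')$, for every $K'$. Our criterion gives no information once a passage ends in a tangency.

It would also be interesting to know whether Theorem~\ref{thm:group} extends to stationary measures. For the equicontinuous actions studied in~\cite{CJ}, all stationary measures are invariant. Here the group contains Anosov elements, so a different argument is needed.

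\end{document}
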